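\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6in,8.6in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^N}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\ga}{\gamma_{N,s}}
\newcommand{\ka}{\kappa_{N,s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\M}{\mathcal M_Y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\underline{\bf #1:}}

\begin{document}
\title[The Hardy constant and stable solutions]{Fractional equations with nonhomogeneous terms\\ and arbitrary growth: the Hardy constant\\ and the regularity of stable solutions}
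\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional Laplacian, polyharmonic operator, Hardy inequality, stable solutions, extremal solution, supercritical growth, Mellin transform.}

\begin{abstract}
We consider stable solutions of
$$\Ds u=K(x)F(u)+f(x)$$
in dimension $N>2s$, $N\ge2$, where $s>0$ is a real number and $F$ is any nonnegative nondecreasing $C^1$ function. For every $s\geq 7/8$ we prove that an interior H\"older estimate independent of $F$ holds if and only if
$$\frac{\Gamma(\frac N2)\Gamma(1+s)}{\Gamma(\frac{N-2s}{2})}>\frac{\Gamma^2(\frac{N+2s}{4})}{\Gamma^2(\frac{N-2s}{4})}.$$
For $s=1$ this is the range $N\le 9$ of Cabr\'e, Figalli, Ros-Oton and Serra, and for the bilaplacian it is $N\le12$. For every $s\in(0,1)$ the same inequality is necessary and sufficient for all extremal solutions in a ball to be bounded. Without symmetry, we obtain the estimate for $N\le 8s+2$ if $1/2\le s<1$ and for $N<10s$ if $s<1/2$. As a consequence, in these dimensions a bounded positive solution of the nonhomogeneous equation in $\Rn$ persists up to and including the maximal size of the perturbation, however fast $F$ grows.

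\medskip
\noindent\emph{\bf 2020 MSC:} 35R11, 35B65, 35B35, 35J61, 35J30
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the nonhomogeneous equation
\begin{equation}\tag{$E_{K,F,f}$}\label{E}
\Ds u=K(x)F(u)+f(x),
\end{equation}
where $s>0$, $N\geq2$, $N>2s$, and no upper bound is imposed on the growth of $F$. The operator $\Ds$ is the Fourier multiplier $|k|^{2s}$. It acts, in the sense of distributions, on the space $L^1_s$ of functions with
$$\|u\|_{L^1_s}:=\int_{\Rn}\frac{|u(x)|}{(1+|x|)^{N+2s}}\dd x<\infty .$$
Two constants govern the problem. The first is the best constant in the Hardy inequality \cite{He,Y}
\begin{equation}\label{hardy}
\ga\int_{\Rn}\frac{\varphi^2}{|x|^{2s}}\dd x\le\|\varphi\|_s^2:=\int_{\Rn}|(-\Delta)^{s/2}\varphi|^2\dd x,\qquad
\ga=4^s\frac{\Gamma^2(\frac{N+2s}4)}{\Gamma^2(\frac{N-2s}4)} .
\end{equation}
The second appears in the singular solution of $\Ds U=e^U$,
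\begin{equation}\label{U}
U(x)=\log\frac{\ka}{|x|^{2s}},\qquad \ka=4^s\frac{\Gamma(\frac N2)\Gamma(1+s)}{\Gamma(\frac{N-2s}2)} .
\end{equation}
The following assumptions are in force throughout.
\begin{enumerate}
\item[${\bf (K)}$] {\it $K>0$, and $\log K$ is smooth and bounded on $\Rn$ together with each of its derivatives.}
\item[${\bf (F)}$] {\it $F$ is $C^1$, nonnegative and nondecreasing on an interval containing the values taken by the solution in the set where the equation holds.}
\end{enumerate}

\begin{definition}
Let $\Omega\subset\Rn$ be open and $f\in C^3(\Omega)$. A function $u\in L^1_s\cap L^\infty_{\rm loc}(\Omega)$ is a {\em stable solution} of \eqref{E} in $\Omega$ if it satisfies the equation in $\mathcal D'(\Omega)$ and
$$\int_\Omega KF'(u)\varphi^2\dd x\le\|\varphi\|_s^2\qquad\mbox{for all }\varphi\in C_c^\infty(\Omega).$$
By the usual bootstrap, such a function belongs to $C^1(\Omega)$.
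\end{definition}

Bhakta, Chakraborty and Pucci \cite{BCP} asked whether positive solutions of fractional Hardy--Sobolev equations in $\Rn$ survive a nonhomogeneous perturbation. For the critical power, $s\in(0,1)$ and small $f\ge0$ they found two solutions, under suitable conditions on $K$. The first one is a local minimizer of the energy, hence stable. Their compactness comes from a Palais--Smale decomposition, which is tied to critical growth. We take up the survival question for regular coefficients, with no smallness of $f$ and no restriction on the growth of $F$. The minimal solution is then still stable, and the issue is whether it stays bounded as the perturbation increases to its largest admissible size. Thus one needs to know {\em in which dimensions stability alone implies an a priori bound}. Since $e^U=\ka|x|^{-2s}$, the singular solution \eqref{U} satisfies the stability inequality unless
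\begin{equation}\tag{H}\label{H}
\ka>\ga .
\end{equation}
So \eqref{H} is the natural conjecture.

For $s=1$, condition \eqref{H} reads $N\le9$, and the question is a well known problem of Brezis and V\'azquez \cite{BV}. It was solved in the radial case by Cabr\'e and Capella \cite{CC}, and in general by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}, whose interior estimate requires only $F\ge0$.

For $s\in(0,1)$, condition \eqref{H} holds when $N\le7$, when $N=8$ and $s>0.28\ldots$, and when $N=9$ and $s>0.63\ldots$; see \cite{RO}. Ros-Oton and Serra \cite{RS} proved that the extremal solution of the Dirichlet problem is bounded for convex $F$ if $N<4s$, and also if $N<10s$ and $FF''/(F')^2$ has a limit at infinity. Ros-Oton \cite{RO} reached \eqref{H} for $F(u)=e^u$ in domains with reflection symmetries. For general nonlinearities in a ball, Sanz-Perela \cite{SP} obtained $2\le N<2(s+2+\sqrt{2(s+1)})$. Cabr\'e and Sanz-Perela \cite{CS} proved a universal interior estimate for $s=1/2$, $N\le4$ and nonnegative convex $F$.

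For $s=2$, condition \eqref{H} reads $N\le12$. This range is known for extremal solutions with the exponential nonlinearity \cite{DDGM,DGGW}. For general convex nonlinearities we refer to \cite{CEG}, which treats $N\le5$ under Navier conditions, and to \cite{W}, which treats $N\le9$ in a ball. We are not aware of any order $s\neq1$ for which the range \eqref{H} had been reached for general $F$, even among radial solutions.

\medskip
We say that $(N,s)$ satisfies ${\bf (D)}$ if one of the following holds:
$$s\ge1\ \mbox{ and \eqref{H}};\qquad \tfrac12\le s<1\ \mbox{ and }N\le 8s+2;\qquad 0<s<\tfrac12\ \mbox{ and }N<10s .$$
Our main result is the following.

\begin{theorem}\label{th:main}
Let $u$ be a stable solution of \eqref{E} in $B_1$ and put $M=\|u\|_{L^1_s}+\|f\|_{C^3(B_1)}$.

$(i)$ If ${\bf (D)}$ holds, then
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\overline B_{1/2})}\le CM .
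\end{equation}

$(ii)$ If \eqref{H} holds, $K$ is radial, and $u$ is radial and radially nonincreasing in $B_1$, then $u\le CM$ in $B_1$.

$(iii)$ If \eqref{H} fails, there are nonlinearities $F_k$ and stable solutions $u_k$ of $(E_{1,F_k,0})$ in $B_1$ which are bounded in $L^1_s$ and satisfy $\sup_{B_{1/2}}u_k\to\infty$.

\noindent Here $\alpha>0$ depends only on $N$ and $s$, and $C$ depends only on $N$, $s$ and the bounds in ${\bf (K)}$. In particular, neither depends on $F$.
\end{theorem}

\begin{remark}\label{r:sharp}
For $s\ge7/8$, conditions ${\bf (D)}$ and \eqref{H} are equivalent (Proposition~\ref{p:gamma}), so Theorem~\ref{th:main} determines exactly when \eqref{holder} holds. If $s$ is an integer, $\|u\|_{L^1_s}$ may be replaced by $\|u\|_{L^1(B_1)}$, by setting $u=0$ outside $B_1$. For $s<7/8$ we fall short of the conjectured range in the nonradial case. For instance, when $s=1/2$ we obtain $N\le6$, while \eqref{H} allows $N\le8$. We do not treat the singular coefficients of \cite{BCP}.
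\end{remark}

The first application answers the survival question in $\Rn$. We denote by $I=(-\Delta)^{-s}$ the Riesz potential, whose kernel is a positive multiple of $|x|^{2s-N}$.

\begin{theorem}\label{th:Rn}
Assume ${\bf (D)}$ and let $0\le f\in C^3_c(\Rn)$, $f\not\equiv0$. Let $F\in C^1([0,\infty))$ be nondecreasing, with $F(u)/u\to\infty$ as $u\to\infty$ and $F(u)=O(u^q)$ as $u\to0$ for some $q>\frac N{N-2s}$. Then there is $\lambda^*\in(0,\infty)$ such that, for $\lambda>0$, the equation
\begin{equation}\label{int}
u=I\big(KF(u)+\lambda f\big)\quad\mbox{in }\Rn
\end{equation}
has a bounded positive solution if and only if $\lambda\le\lambda^*$.
\end{theorem}

The second application concerns $s\in(0,1)$, a bounded smooth domain $\Omega$, and the problem
\begin{equation}\label{dir}
\Ds u=\lambda F(u)\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ in }\Rn\setminus\Omega .
\end{equation}
Call $F\in C^1([0,\infty))$ {\em admissible} if it is nondecreasing, $F(0)>0$ and $F(u)/u\to\infty$ as $u\to\infty$. By \cite[Proposition~1.2]{RS}, there is then $\lambda^*\in(0,\infty)$ such that \eqref{dir} has no bounded solution for $\lambda>\lambda^*$, and has a bounded minimal solution $u_\lambda$, which is stable, for $0<\lambda<\lambda^*$. As $\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution $u^*\in L^1(\Omega)$, the {\em extremal solution}.

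\begin{theorem}\label{th:ext}
Let $s\in(0,1)$.

$(i)$ If $\Omega$ is a ball, then $u^*$ is bounded for every admissible $F$ if and only if \eqref{H} holds.

$(ii)$ If ${\bf (D)}$ holds and $F$ is admissible, then $u^*\in L^\infty_{\rm loc}(\Omega)$. If moreover $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{theorem}

Let us describe the method for $K\equiv1$ and $f\equiv0$. As in \cite{CC,CFRS}, we use the derivative $Xu$ along a vector field $X=\eta(|x|)\,x\cdot\nabla$, where $\eta$ is close to a power. However, we do not insert $Xu$ in the stability inequality. Since $F'\ge0$, stability says that multiplication by $F'(u)$ is a contraction from the energy space to its dual. This multiplication maps $Xu$ to $X\Ds u$. Hence, up to a localization error,
$$\|X\Ds u\|_{-s}\le\|Xu\|_s ,$$
an inequality in which $F$ no longer appears. After averaging over dilations, both sides are diagonal in the Mellin representation used by Herbst \cite{He} and Yafaev \cite{Y} to prove \eqref{hardy}. Regularity is thereby reduced to an inequality for the modulus of a quotient of Gamma functions, in the spirit of the small gain criterion of control theory \cite{Z}. At zero frequency this inequality is exactly \eqref{H}. The argument needs no extension problem, monotonicity formula or maximum principle, which is why it applies to all orders.

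Section~\ref{sec2} contains the basic weighted estimate, Theorem~\ref{th:point}. In Section~\ref{sec3} we deduce Theorems~\ref{th:main}--\ref{th:ext} from it. The inequalities for Gamma functions are proved in Appendix~\ref{app}.

\medskip
{\bf Notation:} We set $a=\frac{N-2s}2$. The space $\dot H^s\subset L^{2N/(N-2s)}$ is the completion of $C_c^\infty(\Rn)$ for $\|\cdot\|_s$. Its dual has the scalar product $\langle\mu,\nu\rangle_{-s}=\int\mu\,I\nu$ and the norm $\|\cdot\|_{-s}$. Balls $B_r$ are centred at $0$, $u_+=\max\{u,0\}$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. The letters $c$, $C$ stand for positive constants whose value may change.

\section{A weighted estimate at a point}\label{sec2}
We first recall two known facts. The first is interior regularity for the linear equation. Fix a noninteger $\nu\in(2s+2,2s+3)$. If $h\in L^1_s$ and $\Ds h=f$ in $B_R$, then for $r<R$
\begin{equation}\label{reg}
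\|h\|_{C^\nu(B_r)}\le C_{r,R}\big(\|h\|_{L^1_s}+\|f\|_{C^3(B_R)}\big).
\end{equation}
The second is the Mellin diagonalization of $\Ds$; see \cite{Y}. Let $Y$ run through a real orthonormal basis of spherical harmonics, let $\ell$ be the degree of $Y$, and put
\begin{gather*}
\M\varphi(z)=\int_{\Rn}\varphi(x)\,Y\big(\tfrac x{|x|}\big)|x|^{-z-N}\dd x,\qquad G(w)=2^s\frac{\Gamma(\frac w2+s)}{\Gamma(\frac w2)},\\
\Lambda_\ell(z)=G(\ell-z)\,G(\ell+2a+z),\qquad \Theta_\ell(\xi)=|G(\ell+a+i\xi)|^2 .
\end{gather*}
Then
\begin{gather}
I\big(|x|^{z-2s}Y\big)=\Lambda_\ell(z)^{-1}|x|^zY\qquad\mbox{for }-2a<\re z<0,\label{riesz}\\
\begin{aligned}
\|\varphi\|_s^2&=\sum_Y\int_\R\Theta_\ell(\xi)\,\big|\M(|x|^a\varphi)(i\xi)\big|^2\frac{\dd\xi}{2\pi},\\
\|\varphi\|_{-s}^2&=\sum_Y\int_\R\Theta_\ell(\xi)^{-1}\big|\M(|x|^{a+2s}\varphi)(i\xi)\big|^2\frac{\dd\xi}{2\pi}.
\end{aligned}\label{planch}
\end{gather}
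Note that $\ga=G(a)^2$ and $\ka=G(2)G(2a)$. By Stirling's formula, as $|w|\to\infty$ with $\re w\ge-1$,
\begin{equation}\label{stir}
G(w)\sim w^s,\qquad(\log G)'(w)=O(|w|^{-1}),\qquad(\log G)''(w)=-sw^{-2}+O(|w|^{-3}).
\end{equation}
The dimension enters the proof only through the function
$$\Psi_s(w)=\frac{G(w+a)^2}{G(w)G(w+2a)}$$
and the following proposition, which is proved in Appendix~\ref{app}.

\begin{proposition}\label{p:gamma}
If \eqref{H} holds, there is $\beta\in(0,2s)$ such that
\begin{equation}\label{key}
\xi^2|\Psi_s(\ell+i\xi)|^2\le\xi^2+\beta^2\qquad\mbox{for all }\xi\in\R\setminus\{0\}
\end{equation}
when $\ell=0$. If ${\bf (D)}$ holds, there is $\beta\in(0,2s)$ such that \eqref{key} holds for all integers $\ell\ge0$. Moreover ${\bf (D)}$ implies \eqref{H}, and the converse is true for $s\ge7/8$.
\end{proposition}

The next lemma shows that the two highest orders cancel in the quadratic form that we shall use.

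\begin{lemma}\label{l:comm}
Let $X=\sum X_i\partial_i$ with real coefficients $X_i\in C_c^\infty(B_1)$. For $\mu\in C^1_c(\Rn)$ set
$$Q(\mu)=\|X\mu\|_{-s}^2-\|XI\mu\|_s^2 .$$
Both norms are finite, and there are $C$ and $j$, depending only on $N$, $s$, $X$, such that for all $\psi\in C_c^\infty(B_1)$
$$|Q(\mu)|\le C\|\mu\|_{-s}^2,\qquad |\langle X\mu,\psi\mu\rangle_{-s}|\le C\|\psi\|_{C^j}\|\mu\|_{-s}^2 .$$
\end{lemma}

\begin{proof}
Let $J=(-\Delta)^{s/2}$ and $g=J^{-1}\mu$. Then $g\in H^1$, $\|g\|_{L^2}=\|\mu\|_{-s}$ and
$$Q(\mu)=\|J^{-1}XJg\|_{L^2}^2-\|JXJ^{-1}g\|_{L^2}^2 .$$
In Fourier variables, $J^{\pm1}XJ^{\mp1}$ has the kernel $(2\pi)^{-N}i\widehat X(h)\cdot k'\,(|k|/|k'|)^{\pm s}$, where $h=k-k'$. For some $n=n(s)$,
$$|k'|\,\bigg|\Big(\frac{|k|}{|k'|}\Big)^{\pm s}-1\mp s\frac{h\cdot k'}{\langle k'\rangle^2}\bigg|+\bigg|\Big(\frac{|k|}{|k'|}\Big)^{-s}-1\bigg|
\le C\frac{\langle h\rangle^n}{\langle k\rangle}\big(1+|k|^{-s}+|k'|^{-s}\big).$$
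This is Taylor's formula if $|k'|\ge2$ and $|h|\le|k'|/2$. Otherwise it is immediate, because then $|k|+|k'|\le C\langle h\rangle$. A kernel of the form $\langle h\rangle^{-N-1}(1+|k|^{-s}+|k'|^{-s})$ is dominated by an integrable convolution kernel plus a Hilbert--Schmidt kernel, since $2s<N$. Therefore
$$J^{\pm1}XJ^{\mp1}=X\pm sS+R_\pm,\qquad J^{-1}\psi J=\psi+R_0,\qquad S=-\sum_{i,l}(\partial_lX_i)\,\partial_i\partial_l(1-\Delta)^{-1},$$
where $R_\pm$ and $R_0$ are bounded from $L^2$ to $H^1$, the latter with norm at most $C\|\psi\|_{C^j}$. As $X$ is bounded from $L^2$ to $H^{-1}$, we obtain
\begin{align*}
Q(\mu)&=-4s\,(Xg,Sg)_{L^2}+O(\|g\|_{L^2}^2),\\
\langle X\mu,\psi\mu\rangle_{-s}&=(Xg,\psi g)_{L^2}+O(\|\psi\|_{C^j}\|g\|^2_{L^2}).
\end{align*}
Now $S$ is a pseudodifferential operator of order $0$ with real symbol, so $S^*-S$ has order $-1$. Thus $S^*X+X^*S=(S^*-S)X+[S,X]-(\operatorname{div}X)S$ is bounded on $L^2$. Finally $(Xg,\psi g)_{L^2}=-\frac12\int\operatorname{div}(\psi X)g^2$. Both estimates follow.
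\end{proof}

\begin{theorem}\label{th:point}
Let $u$ be a stable solution of \eqref{E} in $B_1$. Assume either that ${\bf (D)}$ holds, or that \eqref{H} holds and $K$, $u$ are radial in $B_1$. Let $M$ be as in Theorem~$\ref{th:main}$ and $L=M+\sup_{B_{1/2}}u_+$. Then there are $\alpha,\delta\in(0,1)$, depending only on $N$ and $s$, such that
\begin{equation}\label{point}
|u(0)|^2+\int_{B_{1/8}}\frac{|u(x)-u(0)|^2}{|x|^{N+2\alpha}}\dd x\le CM^{2\delta}L^{2-2\delta},
\end{equation}
where $C$ depends only on $N$, $s$ and the bounds in ${\bf (K)}$.
\end{theorem}

\begin{proof}
The proof has five steps. In the radial case, only $\ell=0$ is considered below.

\step{Step 1} We split $u$ into a potential and a regular part.

Take smooth radial cut-off functions $0\le\chi\le\tilde\chi\le1$, supported in $B_{1/2}$ and $B_1$, and equal to $1$ on $B_{1/4}$ and $B_{3/4}$ respectively. Put
$$\mu=\chi KF(u),\qquad\tilde\mu=\tilde\chi KF(u),\qquad v=I\mu,\qquad h=u-v .$$
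Then $\mu\in C^1_c(\Rn)$ and $0\le\mu\le\tilde\mu$. Testing the equation with $\tilde\chi$ gives $\|\tilde\mu\|_{L^1}\le CM$, and so $\|v\|_{L^1_s}\le\|I\tilde\mu\|_{L^1_s}\le CM$. We apply \eqref{reg} to $h$ in $B_{1/4}$ and to $u-I\tilde\mu$ in $B_{3/4}$. This yields
\begin{equation}\label{basic}
\|h\|_{C^\nu(B_{1/8})}\le CM,\qquad 0\le v\le I\tilde\mu\le CL\ \mbox{ in }B_{1/2},\qquad\|\mu\|_{-s}^2=\int\mu v\le CML .
\end{equation}
For $\rho>0$ we write $u_\rho(x)=u(\rho x)$, and likewise $v_\rho$, $h_\rho$, $K_\rho$, while $\mu_\rho(x)=\rho^{2s}\mu(\rho x)$. Thus $v_\rho=I\mu_\rho$.

\step{Step 2} We choose the exponent $\alpha$ and the vector field $X$.

For $z=\alpha+i\xi$ let $R=1+\ell+|\xi|$ and
$$q_\ell(z)=(z-2s)\Lambda_\ell(z),\qquad D_\ell(z)=|q_\ell(z)|^2\,\Theta_\ell(\xi)^{-2}-|z|^2 .$$

\noindent{\bf Claim:} There are $\alpha$, with $0<4\alpha<\min\{1,2a,2s\}$, and $c_0>0$ such that $D_\ell(\alpha+i\xi)\ge c_0$ for all $\ell$ and $\xi$.

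Indeed, $|\Lambda_\ell(i\xi)|/\Theta_\ell(\xi)=|\Psi_s(\ell+i\xi)|^{-1}$, so \eqref{key} gives
\begin{equation}\label{D0}
D_\ell(i\xi)\ge(4s^2-\beta^2)\,|\Psi_s(\ell+i\xi)|^{-2}.
\end{equation}
By \eqref{stir}, as $R\to\infty$ we have $|\Lambda_\ell(z)|/\Theta_\ell(\xi)\to1$ and
$$\partial_\alpha\log|\Lambda_\ell(z)|=\re\big[(\log G)'(\ell+2a+\alpha+i\xi)-(\log G)'(\ell-\alpha+i\xi)\big]=O(R^{-2}),$$
uniformly in $\alpha\in[0,1]$. Hence $D_\ell(i\xi)\ge c$ and $|\partial_\alpha D_\ell|\le C$ for $R\ge R_0$. This proves the claim in that region for all small $\alpha$. In the compact region $R\le R_0$, the functions $D_\ell(z)$, $\ell\ge1$, and $D_0(z)/|z|^2$ are continuous near $\alpha=0$, because $\Lambda_0(0)=0$. By \eqref{D0} they are positive at $\alpha=0$, since the only singularity of $\Psi_s$ in $\re w\ge0$ is a simple pole at $0$. The claim follows.

\smallskip
Fix this $\alpha$. Take a real $\theta_0\in C_c^\infty((-1,0))$ with $\int\theta_0^2=1$, let $\theta(\tau)=\eps^{1/2}\theta_0(\eps\tau)$ with $0<\eps<1$, and put
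$$\Theta_\ell^\pm(\xi)=\int_\R\Theta_\ell(\xi+\omega)^{\pm1}\,|\widehat\theta(\omega)|^2\frac{\dd\omega}{2\pi}.$$
By \eqref{stir}, $\Theta_\ell$ is comparable to $R^{2s}$ and $|\partial_\xi^2(\Theta_\ell^{\pm1})|\le CR^{\pm2s-2}$. Hence
$$\big|\Theta_\ell(\xi+\omega)^{\pm1}+\Theta_\ell(\xi-\omega)^{\pm1}-2\Theta_\ell(\xi)^{\pm1}\big|\le C\omega^2\langle\omega\rangle^{2s+2}R^{-2}\,\Theta_\ell(\xi)^{\pm1}.$$
Since $|\widehat\theta|^2/2\pi$ is an even probability density, it follows that $\Theta^\pm_\ell=\Theta_\ell^{\pm1}(1+O(\eps^2R^{-2}))$. Moreover $|z|\le R$ and $|q_\ell(z)|\le CR\,\Theta_\ell(\xi)$. We can therefore fix $\eps=\eps(N,s)$ so that
\begin{equation}\label{symbol}
|q_\ell(z)|^2\Theta_\ell^-(\xi)-|z|^2\Theta_\ell^+(\xi)\ge(c_0-C\eps^2)\Theta_\ell(\xi)\ge c_1>0 .
\end{equation}
From now on $Q$ is the form of Lemma~\ref{l:comm} for the field
$$X=|x|^{-a-\alpha}\theta(\log|x|)\;x\cdot\nabla .$$

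\step{Step 3} We show that
\begin{equation}\label{lower}
c_1\int_{\Rn}\frac{|v-v(0)|^2}{|x|^{N+2\alpha}}\dd x\le\int_0^\infty\rho^{-2\alpha}Q(\mu_\rho)\frac{\dd\rho}\rho .
\end{equation}

Let $-2a<\re z<0$. Fubini's theorem, \eqref{riesz} and the symmetry $\Lambda_\ell(-2a-z)=\Lambda_\ell(z)$ give $\Lambda_\ell(z)\M v(z)=\M(|x|^{2s}\mu)(z)$. Hence
$$\Lambda_\ell(z)\,\M(x\cdot\nabla v)(z)=z\,\M(|x|^{2s}\mu)(z).$$
As $\nabla v=I\nabla\mu$ is bounded, both sides are holomorphic for $-2a<\re z<\min\{1,2s\}$. So the identity holds for $z=\alpha+i\xi$. Consider the functions
$$y=|x|^{-\alpha}(v-v(0)),\qquad g_1=|x|^{-\alpha}x\cdot\nabla v,\qquad g_2=|x|^{2s-\alpha}x\cdot\nabla\mu ,$$
which belong to $L^2(|x|^{-N}{\rm d}x)$. Integrating by parts in the radial variable, we find
$$\M g_1(i\xi)=z\,\M y(i\xi),\qquad\M g_2(i\xi)=q_\ell(z)\,\M y(i\xi).$$
By the definition of $X$,
$$|x|^aXv_\rho=\rho^\alpha\theta(\log|x|)\,g_1(\rho x),\qquad|x|^{a+2s}X\mu_\rho=\rho^\alpha\theta(\log|x|)\,g_2(\rho x).$$
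We insert these expressions in \eqref{planch} and apply Plancherel's theorem in the variable $\log\rho$. This gives
\begin{align*}
\int_0^\infty\rho^{-2\alpha}\|X\mu_\rho\|_{-s}^2\frac{\dd\rho}\rho&=\sum_Y\int_\R|q_\ell(z)|^2\,\Theta^-_\ell(\xi)\,|\M y(i\xi)|^2\frac{\dd\xi}{2\pi},\\
\int_0^\infty\rho^{-2\alpha}\|Xv_\rho\|_{s}^2\frac{\dd\rho}\rho&=\sum_Y\int_\R|z|^2\,\Theta^+_\ell(\xi)\,|\M y(i\xi)|^2\frac{\dd\xi}{2\pi}.
\end{align*}
The first line is finite, since $\Theta_\ell^-\le C$ and $g_2\in L^2(|x|^{-N}{\rm d}x)$. By \eqref{symbol} so is the second, and subtraction gives \eqref{lower}.

\step{Step 4} We use stability to prove that, for $0<\rho\le1/8$,
\begin{equation}\label{small}
Q(\mu_\rho)\le C\big(\rho^{2a}m_\rho^2+\rho\, m_\rho L+\rho ML\big),\qquad\mbox{where }m_\rho=\int_{B_2}\mu_\rho\dd x .
\end{equation}

Let $V=\rho^{2s}K_\rho F'(u_\rho)\ge0$ and $\psi=X\log K_\rho$. Then $\|\psi\|_{C^j}\le C\rho$ by ${\bf (K)}$. Since $\mu_\rho=\rho^{2s}K_\rho F(u_\rho)$ in $B_1$, the chain rule gives
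$$g:=X\mu_\rho-\psi\mu_\rho=V\,Xu_\rho .$$
Let $H_0$ be the closure of $C_c^\infty(B_{1/\rho})$ in $\dot H^s$. By stability and Fatou's lemma, $\int V\varphi^2\le\|\varphi\|_s^2$ for $\varphi\in H_0$. By \eqref{basic}, the compactly supported function $Xh_\rho$ has $C^{\nu-1}$ norm at most $C\rho M$. As $\nu-1>2s+1$,
\begin{equation}\label{Xh}
\|Xh_\rho\|_{H^{2s+1}}\le C\rho M .
\end{equation}
In particular $Xu_\rho=Xv_\rho+Xh_\rho$ is an element of $\dot H^s$ supported in $B_1$, so it lies in $H_0$.

Given $\varphi\in\dot H^s$, write $\varphi=\varphi_0+\varphi_1$ with $\varphi_0\in H_0$ and $\varphi_1\perp H_0$. As $V\ge0$, the Cauchy--Schwarz inequality yields
$$\Big|\int g\varphi_0\Big|\le\Big(\int V(Xu_\rho)^2\Big)^{1/2}\Big(\int V\varphi_0^2\Big)^{1/2}\le\|Xu_\rho\|_s\|\varphi_0\|_s .$$
On the other hand $\Ds\varphi_1=0$ in $B_{1/\rho}$. We apply \eqref{reg} and the Sobolev inequality to $\varphi_1(\cdot/\rho)$, whose norm is $\rho^a\|\varphi_1\|_s$. This gives $\|\varphi_1\|_{C^1(B_1)}\le C\rho^a\|\varphi_1\|_s$, and therefore
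$$\Big|\int g\varphi_1\Big|=\Big|\int\mu_\rho\big(X\varphi_1+(\operatorname{div}X+\psi)\varphi_1\big)\Big|\le C\rho^am_\rho\|\varphi_1\|_s .$$
Since the decomposition of $\varphi$ is orthogonal, we conclude that
\begin{equation}\label{contr}
\|g\|_{-s}^2\le\|Xu_\rho\|_s^2+C\rho^{2a}m_\rho^2 .
\end{equation}

It remains to replace $g$ by $X\mu_\rho$ and $u_\rho$ by $v_\rho$. Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Lemma~\ref{l:comm} applied to $\zeta\mu_\rho$, the positivity of $\mu$ and \eqref{basic} give
$$\|X\mu_\rho\|_{-s}^2-\|g\|_{-s}^2\le2\langle X\mu_\rho,\psi\mu_\rho\rangle_{-s}\le C\rho\|\zeta\mu_\rho\|_{-s}^2\le C\rho\int_{B_2}\mu_\rho v_\rho\le C\rho\,m_\rho L .$$
Moreover, by an integration by parts, \eqref{Xh} and \eqref{basic},
$$\|Xu_\rho\|_s^2-\|Xv_\rho\|_s^2=2\int Xv_\rho\,\Ds Xh_\rho+\|Xh_\rho\|_s^2\le C\rho M\|v_\rho\|_{L^2(B_1)}+C\rho^2M^2\le C\rho ML .$$
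Together with \eqref{contr}, these two bounds prove \eqref{small}.

\step{Step 5} Conclusion.

We have $m_\rho=\rho^{-2a}\int_{B_{2\rho}}\mu$ and $v(0)=c\int|x|^{-2a}\mu$. Hence $m_\rho\le C\min\{\rho^{-2a}M,L\}$, and for $\rho\le1$ the number $M$ obeys the same bound. Put $\sigma=\min\{1,2a\}$ and $\delta=\sigma/(8a)\le1/4$. Then \eqref{small} gives
$$Q(\mu_\rho)\le C\rho^\sigma L\min\{\rho^{-2a}M,L\}\le C\rho^{\sigma/2}M^{2\delta}L^{2-2\delta}\qquad\mbox{for }\rho\le1/8 .$$
For $\rho\ge1/8$, Lemma~\ref{l:comm} and \eqref{basic} give
$$Q(\mu_\rho)\le C\|\mu_\rho\|_{-s}^2=C\rho^{-2a}\|\mu\|_{-s}^2\le C\rho^{-2a}ML .$$
Since $2\alpha<\sigma/2$ and $M\le L$, the right-hand side of \eqref{lower} is at most $CM^{2\delta}L^{2-2\delta}$. As $u=v+h$ and $|\nabla h|\le CM$ in $B_{1/8}$, this bounds the integral in \eqref{point}. Finally, $|u(0)|$ is at most the mean of $|u|+|u-u(0)|$ over $B_{1/8}$.
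\end{proof}

\section{Proof of the main theorems}\label{sec3}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
$(i)$ Let $x_0\in B_{3/4}$ and $0<r\le1/4$. The function $u(x_0+r\,\cdot)$ is a stable solution in $B_1$ of an equation of the same form, with the same bounds in ${\bf (K)}$. The corresponding value of $M$ is at most $Cr^{-N}M$. Hence Theorem~\ref{th:point} gives
$$|u(x_0)|\le C(r^{-N}M)^\delta\Big(r^{-N}M+\sup_{B_{r/2}(x_0)}|u|\Big)^{1-\delta}.$$
Let $d(x)=\frac34-|x|$ and $\Phi=\sup_{B_{3/4}}d^N|u|$, which is finite. Choosing $r=d(x_0)/4$ we get $\Phi\le CM^\delta(M+\Phi)^{1-\delta}$, and so $\Phi\le CM$. In particular $|u|\le CM$ in $B_{5/8}$.

Now apply Theorem~\ref{th:point} once more, with $r=1/8$ and $x_0\in\overline B_{1/2}$:
$$\int_{B_{1/64}(x_0)}\frac{|u(x)-u(x_0)|^2}{|x-x_0|^{N+2\alpha}}\dd x\le CM^2 .$$
Let $x_0,x_1\in\overline B_{1/2}$ with $\varrho=|x_0-x_1|\le1/128$. Averaging $|u-u(x_0)|+|u-u(x_1)|$ over $B_\varrho(x_0)\subset B_{2\varrho}(x_1)$ gives $|u(x_0)-u(x_1)|\le CM\varrho^\alpha$. This proves \eqref{holder}.

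\smallskip
$(ii)$ Here $L\le M+|u(0)|$. Thus \eqref{point} gives $|u(0)|\le CM^\delta(M+|u(0)|)^{1-\delta}$, whence $u\le u(0)\le CM$ in $B_1$.

\smallskip
$(iii)$ We approximate the singular solution \eqref{U} by a standard argument; compare \cite{BV,SP2}. The function $H=U-I({\bf 1}_{B_1}e^U)$ belongs to $L^1_s$ and satisfies $\Ds H=0$ in $B_1$. It is bounded in $B_1$: near $0$ by \eqref{reg}, and elsewhere because both terms are bounded. Let $F_k(u)=e^u$ for $u\le k$ and $F_k(u)=e^k(1+u-k)$ for $u\ge k$. Starting from $H$, the iterates of the map $w\mapsto H+I({\bf 1}_{B_1}F_k(w))$ increase to a fixed point $u_k$, and $H\le u_k\le u_{k+1}\le U$. So $(u_k)_k$ is bounded in $L^1_s$. Each $u_k$ is bounded in $B_1$, since $F_k(U)\in L^p(B_1)$ for all $p<\infty$. It is stable by \eqref{hardy}, because $F_k'(u_k)\le e^U\le\ga|x|^{-2s}$.

Let $w=U-\lim_ku_k\ge0$. Then $w=I\big({\bf 1}_{B_1}e^U(1-e^{-w})\big)$, which lies in $\dot H^s$ because $e^U\in L^{2N/(N+2s)}(B_1)$. By \eqref{hardy},
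$$\int_{B_1}e^Uw^2\le\|w\|_s^2=\int_{B_1}e^U(1-e^{-w})\,w .$$
As $1-e^{-w}<w$ wherever $w>0$, we get $w=0$ a.e. in $B_1$. Hence $\sup_{B_{1/2}}u_k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:Rn}$]
\step{Step 1} The minimal solutions.

If \eqref{int} has a bounded nonnegative supersolution, then monotone iteration from $0$ gives a bounded minimal solution $u_\lambda$, and the same is true for all smaller $\lambda>0$. The function $W=If$ is comparable to $\langle x\rangle^{-2a}$, and $I(W^q)\le CW$ because $2aq>N$. So $2\lambda W$ is a supersolution for small $\lambda$. Let $\lambda^*>0$ be the supremum of those $\lambda$ for which a bounded positive solution exists.

For any unit ball $B$, equation \eqref{int} gives $\int_BF(u_\lambda)\le C\int_Bu_\lambda$. As $F$ is superlinear,
\begin{equation}\label{L1}
\int_Bu_\lambda\dd x\le C\qquad\mbox{uniformly in $B$ and $\lambda<\lambda^*$.}
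\end{equation}
Since $u_\lambda\ge\lambda W$, it follows that $\lambda^*<\infty$.

\step{Step 2} Each $u_\lambda$ is stable.

For $0<\lambda'<\lambda$ let $w=u_\lambda-u_{\lambda'}>0$ and $V=K\big(F(u_\lambda)-F(u_{\lambda'})\big)/w\ge0$. Then $I(Vw)\le w$. By Schur's test with the function $V^{1/2}w$, the operator $V^{1/2}IV^{1/2}$ has norm at most $1$ on $L^2$. Equivalently, $\int V\varphi^2\le\|\varphi\|_s^2$ for all $\varphi\in\dot H^s$. As $\lambda'\uparrow\lambda$, minimality gives $u_{\lambda'}\uparrow u_\lambda$, so $V\to KF'(u_\lambda)$ pointwise. Fatou's lemma yields stability.

\step{Step 3} By \eqref{L1}, all translates of the functions $u_\lambda$ are uniformly bounded in $L^1_s$. Theorem~\ref{th:main}$(i)$ gives $\sup_{\lambda<\lambda^*}\|u_\lambda\|_{L^\infty(\Rn)}<\infty$. By monotone convergence, $\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is a bounded positive solution for $\lambda=\lambda^*$.
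\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:ext}$]
We have $\|u_\lambda\|_{L^1}\le\|u^*\|_{L^1}$. Under ${\bf (D)}$, Theorem~\ref{th:main}$(i)$ and scaling bound $u_\lambda$ on compact subsets of $\Omega$, uniformly in $\lambda$. If $\Omega$ is convex, then \cite[Proposition~1.8]{RS} gives $u_\lambda\le C\|u_\lambda\|_{L^1}$ in a neighbourhood of $\partial\Omega$, where $C$ and the neighbourhood do not depend on $\lambda$. This proves $(ii)$.

Let now $\Omega=B_1$. Then $u_\lambda$ is radially decreasing by the moving plane method (see \cite{SP}). Under \eqref{H}, Theorem~\ref{th:main}$(ii)$ shows that $u^*$ is bounded.

Suppose finally that \eqref{H} fails, and set
$$u(x)=2s\int_{|x|}^1(1-r^2)^{s-1}\frac{\dd r}r\ \mbox{ in }B_1,\qquad u=0\ \mbox{ outside }B_1 .$$
The function $h=u+2s\log|x|$ is smooth in $B_1$, and $x\cdot\nabla h=2s-2s(1-|x|^2)_+^{s-1}$ in $\Rn$. It is known that $\Ds(1-|x|^2)_+^{s-1}=0$ in $B_1$; see \cite{Dy}. Hence $(x\cdot\nabla+2s)\Ds h=0$ in $B_1$. Being smooth and homogeneous of degree $-2s$, the function $\Ds h$ vanishes in $B_1$. Thus $\Ds u=\ka|x|^{-2s}$ in $B_1$. Since $u$ is continuous across $\partial B_1$, it is the Green potential of this right-hand side, and in particular $u\in\dot H^s$.

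Define $F$ on $[0,\infty)$ by $F(u(x))=\ka|x|^{-2s}$ for $0<|x|\le1$. Then
$$F'(u(x))=\ka|x|^{-2s}(1-|x|^2)^{1-s}\le\ga|x|^{-2s}.$$
So $F$ is admissible and strictly convex, and $u$ is an unbounded solution of \eqref{dir} with $\lambda=1$. Assume that $u^*$ is bounded.

If $\lambda^*\ge1$, monotone iteration gives a solution $u_1\le\min\{u,u^*\}$ for $\lambda=1$. Then $w=u-u_1\not\equiv0$, and strict convexity and \eqref{hardy} lead to the contradiction
$$\|w\|_s^2=\int_{B_1}\big(F(u)-F(u_1)\big)w<\int_{B_1}F'(u)w^2\le\|w\|_s^2 .$$

If $\lambda^*<1$, then $u^*\le u$ and $\lambda^*F'(u^*)\le\lambda^*\ga|x|^{-2s}$. So the linearization at $u^*$ is coercive. Extend $F$ by the constant $F(0)$ to negative values. The implicit function theorem in $C(\overline B_1)$ then yields bounded solutions for some $\lambda>\lambda^*$, which is again impossible. Hence $u^*$ is unbounded.
\end{proof}

\appendix
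\section{}\label{app}
Here we prove Proposition~\ref{p:gamma}. We regard $a>0$ and the order as independent parameters, and we write $b=a/2$, $w=x+i\xi$ and $T=\xi^2$. Put $\rho_s(t)=\frac{1-e^{-2st}}{1-e^{-2t}}$. Gauss' formula for the digamma function gives, for $x>0$,
\begin{equation}\label{A1}
(\log G)'(w)=\int_0^\infty e^{-wt}\rho_s(t)\dd t,\qquad
\log\Psi_s(w)=\int_0^\infty e^{-wt}(1-e^{-at})^2\rho_s(t)\frac{\dd t}t .
\end{equation}
In particular
\begin{equation}\label{A2}
\Psi_1(w)=\frac{(w+a)^2}{w(w+2a)},\qquad\Psi_{s+\sigma}(w)=\Psi_s(w)\,\Psi_\sigma(w+2s).
\end{equation}
Let $r_s=\lim_{w\to0}w\Psi_s(w)$. Then $r_s=2s\ga/\ka$, so \eqref{H} means $r_s<2s$. Moreover $r_1=b$ and $r_{s+\sigma}=r_s\Psi_\sigma(2s)$. By \eqref{A1}, both $r_s$ and $\Psi_s(x)$ are nondecreasing in $a$. A direct computation gives
\begin{equation}\label{A3}
r_s=12\,s\,k(s)\quad\mbox{if }a=4,\qquad\mbox{where }k(s)=\frac{s+1}{(s+2)(s+3)} .
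\end{equation}

We shall use that $t/\sinh t$ is the Fourier transform of the probability density $\varpi(y)=\frac\pi4\cosh^{-2}\frac{\pi y}2$. Also, for $0<s<1$, the function $\sinh st/\sinh t$ is the Fourier transform of
$$\nu_s(y)=\frac{\sin\pi s}{2(\cosh\pi y+\cos\pi s)},$$
which is positive and has mass $s$ and second moment $s(1-s^2)/3$. Finally,
\begin{equation}\label{A4}
\log\frac{T+q^2}{T+p^2}=2\int_0^\infty(e^{-pt}-e^{-qt})\cos\xi t\,\frac{\dd t}t,\qquad
e^{-t}\rho_\sigma(t)=\frac t{\sinh t}\int_0^\sigma e^{-2\tau t}\dd\tau .
\end{equation}

\begin{lemma}\label{L:rad}
If \eqref{H} holds, then \eqref{key} holds for $\ell=0$ with some $\beta<2s$.
\end{lemma}

\begin{proof}
The function $\xi^2(|\Psi_s(i\xi)|^2-1)$ is continuous on $\R$, and it is negative for large $|\xi|$ by \eqref{stir}. So it suffices to show that it is smaller than $4s^2$ at every point. Let $P(x,\xi)=\partial_x\log|G(x+i\xi)|^2$. Since $wG(w+2)=(w+2s)G(w)$, we have to prove that
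$$E(\xi):=\log\frac{|G(2+i\xi)G(2a+i\xi)|^2}{|G(a+i\xi)|^4}=\int_a^{2a}P(x,\xi)\dd x-\int_2^aP(x,\xi)\dd x>0 .$$
Condition \eqref{H} says that $E(0)>0$.

By \eqref{A1}, $P(x,\cdot)$ is the Fourier transform of $e^{-x|t|}\rho_s(|t|)$. For $s<1$ we have $\rho_s=e^{(1-s)t}\sinh st/\sinh t$. For $s\ge1$ we have $\rho_s=1+e^{-2t}\rho_{s-1}$, to which \eqref{A4} applies. In both cases $P>0$ for $x>(1-s)_+$. As $N\ge2$ gives $a\ge1-s$, this settles the case $a\le2$.

Let $a>2$. For $x\ge2$, by \eqref{A4},
$$P(x,\xi)=\int_{x-1}^{x-1+2s}Z(\tau,\xi)\dd\tau,\qquad Z(\tau,\xi)=\int_0^\infty\frac\tau{\tau^2+y^2}\big(\varpi(y+\xi)+\varpi(y-\xi)\big)\dd y .$$
With $p=\cosh\pi\xi$ and $q=\cosh\pi y$ we have
$$\frac{\varpi(y+\xi)+\varpi(y-\xi)}{2\varpi(y)}=\frac{(1+pq)(1+q)}{(p+q)^2}.$$
The logarithmic derivative of this expression in $q$ is $\frac1{q+1/p}+\frac1{q+1}-\frac2{q+p}\ge0$. So $Z(\tau,\xi)/Z(\tau,0)$ is the mean of a nondecreasing function of $y>0$ with the weight $\varpi(y)/(\tau^2+y^2)$. Increasing $\tau$ multiplies this weight by an increasing function of $y$. Hence $Z(\tau,\xi)/Z(\tau,0)$ is nondecreasing in $\tau$, by Chebyshev's inequality. Its mean over $[x-1,x-1+2s]$ with the weight $Z(\tau,0)$ is $P(x,\xi)/P(x,0)$, which is therefore nondecreasing in $x$. Consequently
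$$E(\xi)\ge\frac{P(a,\xi)}{P(a,0)}E(0)>0 .\qedhere$$
\end{proof}

\begin{lemma}\label{L:one}
Let $x>0$ and $\xi\ne0$. Then
\begin{enumerate}
\item[$(a)$] $|\Psi_1(w)|^2\le(T+b^2)/T$;
\item[$(b)$] $|\Psi_1(w)|^2\le\big(T+c^2\Psi_1(x_0)^2\big)/(T+c^2)$, if $0<x_0\le\min\{x,c\}$;
\item[$(c)$] $|\Psi_1(w)|^2\le\big((T+9)/(T+1)\big)^{5/6}$, if $x\ge2$ and $a\le40/9$;
\item[$(d)$] $|\Psi_1(w)|^2\le(T+\frac{14}5b^2)/(T+b^2)$, if $x\ge3$ and $a\le5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=x(x+2a)$ and $d=a^2+2p-2T$. By \eqref{A2},
$$|\Psi_1(w)|^2-1=\frac{a^2d}{(p+T)^2+4a^2T}=\frac{a^2d}{4Td+(p-3T)^2}.$$
We may assume $d>0$. Since $(p-3T)^2\ge2\tau d(p-3T)-\tau^2d^2$ for every real $\tau$,
\begin{equation}\label{A5}
\big(|\Psi_1(w)|^2-1\big)\Big[2(1-\tau)(2-\tau)T+2\tau(1-\tau)p-\tau^2a^2\Big]\le a^2 .
\end{equation}
The choice $\tau=0$ gives $(a)$.

For $(b)$ let $p_0=x_0(x_0+2a)\le p$ and $\tau=p_0/(a^2+2p_0)$. Then
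$$2\tau(1-\tau)p_0-\tau^2a^2=\frac{p_0^2}{a^2+2p_0}=\frac{a^2}{\Psi_1(x_0)^2-1}=:A .$$
Also $2(1-\tau)(2-\tau)\ge A/x_0^2$, because
$$2(a^2+p_0)(2a^2+3p_0)-(x_0+2a)^2(a^2+2p_0)=x_0^2(2x_0+3a)^2\ge0 .$$
So the bracket in \eqref{A5} is at least $A(1+T/c^2)$, which is $(b)$.

For $(c)$ we have $p\ge4+4a\ge a^2$. With $\tau=1/6$ the bracket is at least $\frac{55}{18}T+\frac14a^2\ge a^2(\frac3{20}T+\frac14)$. Hence, by convexity of the integrand,
$$\log|\Psi_1(w)|^2\le\int_{5/3}^{25/3}\frac{\dd y}{T+y}\le\frac56\int_1^9\frac{\dd y}{T+y}.$$

For $(d)$ we have $p\ge9+6a\ge\frac32a^2$, and with $\tau=1/3$ the bracket is at least $\frac{20}9(T+b^2)$.
\end{proof}

\begin{lemma}\label{L:conv}
Let $x,\sigma,\vartheta>0$ and $c>1$. If
$$|\Psi_1(x+i\xi)|^2\le\Big(\frac{T+(c+1)^2}{T+(c-1)^2}\Big)^\vartheta\quad\mbox{for all }\xi\ne0,$$
then
$$|\Psi_\sigma(x+1+i\xi)|^2\le\Big(\frac{T+(c+2\sigma)^2}{T+c^2}\Big)^\vartheta\quad\mbox{for all }\xi .$$
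\end{lemma}

\begin{proof}
By \eqref{A4}, $e^{-|t|}\rho_\sigma(|t|)$ is the Fourier transform of a finite positive even measure. Take logarithms in the hypothesis and convolve in $\xi$ with this measure. This multiplies the integrands in \eqref{A1} and in the first formula of \eqref{A4} by $e^{-t}\rho_\sigma(t)$. Since $(e^{-(c-1)t}-e^{-(c+1)t})e^{-t}\rho_\sigma(t)=e^{-ct}-e^{-(c+2\sigma)t}$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{p:gamma}$]
In view of Lemma~\ref{L:rad}, in each case of ${\bf (D)}$ it suffices to check \eqref{H} and to find $\beta<2s$ with
\begin{equation}\label{goal}
T|\Psi_s(w)|^2\le T+\beta^2\qquad\mbox{for }x\ge1,\ \xi\ne0 .
\end{equation}

\step{Step 1} Let $s<1$ and $N<10s$, that is, $b<2s$.

Fix $\xi\ne0$ and put $\phi(x)=\log|\Psi_1(x+i\xi)|^2$. In terms of $y=((x+a)^2+T)^{-1}$ we have $e^{-\phi}=1-2a^2y+a^2(a^2+4T)y^2$. Hence on $(0,\infty)$ the function $\phi$ increases on an initial interval, possibly empty, and then decreases to $0$. By \eqref{A1}, for $x>0$,
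$$\log|\Psi_s(w)|^2=\sum_{j\ge0}\big[\phi(x+2j)-\phi(x+2j+2s)\big].$$
The intervals involved are disjoint, so the sum is at most the total decrease of $\phi$, which is $\sup\phi$. Lemma~\ref{L:one}$(a)$ gives \eqref{goal} with $\beta=b$, in fact for all $x>0$. Letting $x\to0$ and then $\xi\to0$ we get $r_s\le b<2s$, which is \eqref{H}.

\step{Step 2} Let $1/2\le s<1$ and $N\le8s+2$, that is, $b\le b_0:=(1+3s)/2$.

By Step 1 we may assume $a\ge4s$, so that $\Psi_1(2s)\ge9/5$. As $\rho_{1-s}\ge1-s$, formula \eqref{A1} gives $b=r_s\Psi_{1-s}(2s)\ge(9/5)^{1-s}r_s$. On the other hand $b_0/(2s)\le1+\frac{1-s}2<(9/5)^{1-s}$. Thus \eqref{H} holds.

By \eqref{A1}, $\log|\Psi_s(x+i\,\cdot)|^2=\nu_s*\log|\Psi_1(x+s-1+i\,\cdot)|^2$ for $x\ge1$. We write the bound of Lemma~\ref{L:one}$(a)$ as
$$\log|\Psi_1|^2\le\log\frac{T+4}T-\log\frac{T+4}{T+b_0^2}.$$
The convolution of the first term with $\nu_s$ is computed from \eqref{A4}, since $(1-e^{-2t})\sinh st/\sinh t=e^{-(1-s)t}-e^{-(1+s)t}$. The second logarithm is convex in $T$, so Jensen's inequality applies to it. With $n=(1-s^2)/3$ we obtain
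$$|\Psi_s(w)|^2\le W(T):=\frac{T+(1+s)^2}{T+(1-s)^2}\Big(\frac{T+n+b_0^2}{T+n+4}\Big)^s .$$
The function $T(W(T)-1)$ vanishes at $0$ and tends to $sb_0^2<4s^2$ at infinity. So it suffices to prove $W(T)<1+4s^2/T$ for $T>0$, that is,
$$\log\frac{T+(1+s)^2}{T+4s^2}<\log\frac{T+(1-s)^2}T+s\log\frac{T+n+4}{T+n+b_0^2}.$$
We use the bounds $\frac{q-p}{T+(p+q)/2}\le\log\frac{T+q}{T+p}\le\frac{q-p}{T+\sqrt{pq}}$, valid for $0\le p\le q$, and divide by $1-s$. It is then enough to have
$$\frac{1+3s}{T+2s(1+s)}<\frac{1-s}{T+t_1}+\frac{3s(5+3s)}{4(T+t_2)},\qquad t_1=\frac{(1-s)^2}2,\quad t_2=\frac{59+18s+19s^2}{24}.$$
After multiplication by $T+2s(1+s)$, this becomes
\begin{equation}\label{A6}
\frac{A_2}{T+t_2}<\frac{A_0}{t_2-t_1}+\frac{A_1}{T+t_1},
\end{equation}
where
\begin{gather*}
A_0=\frac{s(9s-1)(47+42s+7s^2)}{96},\qquad A_1=\frac{(1-s)(3s^2+6s-1)}2,\\
A_2=\frac{s(1-s)(5+3s)(59+29s)}{32}.
\end{gather*}
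We have $A_0\ge A_2/3$: this holds at $s=1/2$, and on $[\frac12,1]$ the function $A_0/s$ increases while $A_2/s$ decreases. Also $A_1\ge2A_2/11$, since this is equivalent to $87s^3+58s^2-233s+88\le0$, and this convex polynomial is negative at $1/2$ and zero at $1$. By the Cauchy--Schwarz inequality, the right-hand side of \eqref{A6} is at least $(\sqrt{A_0}+\sqrt{A_1})^2/(T+t_2)$. As $\sqrt{1/3}+\sqrt{2/11}>1$, inequality \eqref{A6} follows.

\step{Step 3} Let $s\ge1$, $r_s<2s$ and $a\le40/9$.

For $s=1$, \eqref{goal} is Lemma~\ref{L:one}$(a)$, so let $s>1$. We first record two consequences of $r_s<2s$ which hold for every $a\ge4$. For $1\le m\le s$ the quotient $r_s/r_m=\Psi_{s-m}(2m)$ is nondecreasing in $a$. Hence \eqref{A3} gives
\begin{equation}\label{A7}
r_m<2m\,k(m)/k(s).
\end{equation}
Taking $m=1$ and using $2^{1/6}>10/9$, we get
\begin{equation}\label{A8}
\frac b2<1+\frac{s(s-1)}{6(s+1)}\le1+\frac{s-1}9\le s^{1/6}\qquad\mbox{if }s\le2 .
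\end{equation}

In the present case it follows that $b<2s^{1/6}$. Indeed, this is clear if $a\le4$ or $s>2$, and otherwise it is \eqref{A8}. Lemma~\ref{L:one}$(c)$, Lemma~\ref{L:conv} with $c=2$, and H\"older's inequality give
$$|\Psi_{s-1}(w+2)|^2\le\Big(\frac{T+4s^2}{T+4}\Big)^{5/6}\le\frac{T+4s^2}{T+4s^{1/3}} .$$
By \eqref{A2} and Lemma~\ref{L:one}$(a)$ we obtain \eqref{goal}:
$$T|\Psi_s(w)|^2\le(T+b^2)\frac{T+4s^2}{T+4s^{1/3}}\le T+4s^2-(4s^{1/3}-b^2).$$

\step{Step 4} Let $s\ge1$, $r_s<2s$ and $a>40/9$.

Then $s>2$ by \eqref{A8}. Put $\beta_n=\frac89r_n$ and $m=\lfloor s\rfloor$. Since $k$ decreases on $[1,\infty)$,
$$\frac{k(m)}{k(s)}\le\frac{k(m)}{k(m+1)}=1+\frac m{(m+2)^2}\le\frac98 .$$
So \eqref{A7} gives $\beta_m<2m$. Let $j\in[2,m]$ be the least integer with $\beta_j<2j$. We claim that
\begin{equation}\label{A9}
T|\Psi_n(w)|^2\le T+\beta_n^2\qquad\mbox{for }x\ge1\mbox{ and }n=2,\dots,j .
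\end{equation}
Note that $\beta_2=\frac89b\,\Psi_1(2)$. If $a\le5$, the case $n=2$ follows from parts $(a)$ and $(d)$ of Lemma~\ref{L:one}, because $\Psi_1(2)>\frac{19}{10}$ and $(\frac89\cdot\frac{19}{10})^2>\frac{14}5$. If $a>5$, it follows from parts $(a)$ and $(b)$ with $x_0=5/2$ and $c=b$. Indeed, $\Psi_1(5/2)/\Psi_1(2)$ decreases in $a$ by \eqref{A1}, and it equals $\frac{216}{245}<\frac89$ at $a=5$. For $2\le n<j$ we have $\beta_n\ge2n$ and $\beta_{n+1}=\beta_n\Psi_1(2n)$. So part $(b)$ with $x_0=2n$ and $c=\beta_n$, applied to $\Psi_1(w+2n)$, leads from $n$ to $n+1$. This proves \eqref{A9}, and we are done if $s=j$.

Let $s>j$. We check that $a^2\le2(2j-1+2a)$. If $j\ge3$, this follows from $\Psi_1(2j-2)=\beta_j/\beta_{j-1}<\frac{2j}{2j-2}$. If $j=2$, then $\beta_2<4$ forces $a<5$, and again it holds. The inequality just checked means $(2j-1)\Psi_1(2j-1)\le2j+1$. Hence Lemma~\ref{L:one}$(b)$ with $x_0=c=2j-1$, followed by Lemma~\ref{L:conv} with $c=2j$, gives
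$$|\Psi_{s-j}(w+2j)|^2\le\frac{T+4s^2}{T+4j^2}.$$
Together with \eqref{A2} and \eqref{A9}, this yields $T|\Psi_s(w)|^2\le T+4s^2-(4j^2-\beta_j^2)$, which is \eqref{goal}.

\step{Step 5} It remains to see that \eqref{H} implies ${\bf (D)}$ for $7/8\le s<1$. If $N\ge10$ then $a>4$, and \eqref{A3} gives $r_s\ge12s\,k(s)\ge2s$. So \eqref{H} forces $N\le9\le8s+2$.
\end{proof}

\end{document}
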